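\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,hyperref}
\usepackage[shortlabels]{enumitem}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{maindefinition}[maintheorem]{Definition}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\GL}{\mathrm{GL}}
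\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PP}{\mathsf{PP}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\Hdg}{\mathrm{Hdg}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ind}{Ind}

\title{Tropicalizations of algebraic cycles on locally symmetric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study which balanced fans in the tropicalization of a locally symmetric variety come from algebraic cycles. We solve the corresponding problem for Hodge classes, on the top stratum, in terms of square-integrable automorphic forms. For $\cA_g$ with level structure we list all Hecke eigensystems that occur. In particular, cusp forms on $\GL_{2n}$ of a suitable weight give tropical cycles, and such a form is reached by an algebraic cycle if and only if it is symplectic and its central $L$-value is nonzero. Dually, we find all cohomological relations among piecewise polynomials with compact support in the top stratum.
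\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\part*{Introduction}

The tropicalization of a subvariety is a balanced fan, and the \emph{lifting problem} asks which balanced fans arise in this way. For an algebraic torus and rational coefficients, all of them do \cite{FS}. We show that for a locally symmetric variety there is an obstruction, and that it is arithmetic. For moduli of abelian varieties it depends on the vanishing of $L$-functions at the center of the critical strip.

Let $X=\Gamma\backslash D$ be a locally symmetric variety of dimension $d\ge2$, with $\Gamma$ neat. Assaf--Brandt--Bruce--Chan--Vlad \cite{ABBCV} study its tropicalization $X^{\trop}$, which has one stratum $\ov\Gamma_F\backslash C(F)$ for each $\Gamma$-orbit of rational boundary components $F$. Here $C(F)$ is an open cone in a vector space $U(F)$. We assume that some stratum has dimension $d$, as happens for Siegel and Hilbert modular varieties and for the unitary varieties $\cA_{g,g}$ of \cite{ABBCV}. Let $Y\subset X^{\trop}$ be the union of the strata of dimension $d$. It is a manifold, and the spaces $U(F)_\QQ$ form a local system $\cU$ on it. Throughout, $1\le c\le d-1$. Put
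\[H^{c,c}(Y)=H^c(Y;\textstyle\bigwedge^c\cU^\vee)=\bigoplus_F H^c\big(\ov\Gamma_F;\bigwedge^cU(F)_\QQ^\vee\big).\]

Let $Z^c(Y)$ be the space of tropical cycles of codimension $c$ on $Y$, with rational weights. A piecewise polynomial $f\in\PP^c(Y)$ of degree $c$ cuts out a tropical cycle $\dv f$. A cohomology class $\alpha$ of degree $2c$ on a smooth projective toroidal compactification $\ov X{}^\Sigma$ has a tropicalization $\trop\alpha\in Z^c(Y)$. The tropicalizations of algebraic classes are exactly those of the algebraic cycles on $X$ with rational coefficients. See Sections~\ref{sec:classes} and~\ref{sec:lifting}.

\begin{maindefinition}
A tropical cycle $T\in Z^c(Y)$ is {\bf algebraic}, respectively {\bf Hodge}, if near each compact subset of $Y$ it agrees with $\trop\alpha$ for some algebraic class, respectively Hodge class, $\alpha$ on some $\ov X{}^\Sigma$.
\end{maindefinition}

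\begin{maintheorem}\label{thm:lifting}
There is an exact sequence
\[\PP^c(Y)\xrightarrow{\ \dv\ }Z^c(Y)\xrightarrow{\ T\mapsto[T]\ }H^{c,c}(Y)\longrightarrow0.\]
Let $\Alg^c\subset\Hdg^c\subset H^{c,c}(Y)$ consist of the classes $[\trop\alpha]$ with $\alpha$ algebraic, respectively Hodge.
\begin{enumerate}
\item A tropical cycle $T$ is algebraic if and only if $[T]\in\Alg^c$. It is Hodge if and only if $[T]\in\Hdg^c$.
\item The space $\Hdg^c\otimes\CC$ consists of the components in $H^{c,c}(Y)\otimes\CC$ of the constant terms of square-integrable harmonic $2c$-forms on $X$.
\end{enumerate}
\end{maintheorem}

\bigskip
\noindent{\bf Moduli of abelian varieties.}
Now let $X=\cA_g[m]$ with $g\ge2$ and $m\ge3$, so that $d=g(g+1)/2$. The groups $\ov\Gamma_F$ are congruence subgroups of $\GL_g(\ZZ)$. Take complex coefficients and pass to the limit over $m$. This gives representations $\Alg^c\subset\Hdg^c\subset H^{c,c}$ of $\Sp_{2g}(\A_f)$.

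A unitary cuspidal automorphic representation $\pi$ of $\GL_n(\A)$ is \emph{symplectic} if $L(s,\pi,\wedge^2)$ has a pole at $s=1$. Write $E(\pi)$ for the infinitesimal character of $\pi_\infty$, a multiset of $n$ numbers. A \emph{parameter} of genus $g$ is a formal sum
\[\psi=[2h+1]\oplus\pi_1[2k_1]\oplus\dots\oplus\pi_s[2k_s],\qquad h\ge0,\quad k_i\ge1,\quad g=h+\sum n_ik_i.\]
Here the $\pi_i$ are symplectic cuspidal representations of $\GL_{n_i}(\A)$, and we require that the sets
\[\{p-k_i+\tfrac12,\ p-k_i+\tfrac32,\ \dots,\ p+k_i-\tfrac12\},\qquad 1\le i\le s,\quad 0<p\in E(\pi_i),\]
partition $\{h+1,\dots,g\}$. The \emph{eigensystem of $\psi$} is the family of Satake parameters, at almost all primes, of the isobaric sum of the $|\cdot|^b$ for $b=-h,\dots,h$ and the $\pi_i|\cdot|^x$ for $x=\frac12-k_i,\dots,k_i-\frac12$. Put
\[c(\psi)=\frac12\Big(d-\frac{h(h+1)}2-\sum_i\frac{n_ik_i^2}2\Big).\]
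Call $\psi$ \emph{unobstructed} if $L(\frac12,\pi_i)\ne0$ for every $i$ with $k_i>h$.

\begin{maintheorem}\label{thm:siegel}
Let $g\ge2$.
\begin{enumerate}
\item The Hecke eigensystems occurring in $\Hdg^c$ are exactly those of the unobstructed parameters $\psi$ of genus $g$ with $c(\psi)=c$.
\item If $\psi$ is such a parameter and all $k_i=1$, then its eigensystem occurs in $\Alg^c$.
\end{enumerate}
\end{maintheorem}

\noindent See Propositions~\ref{prop:necessary}, \ref{prop:hodge} and~\ref{prop:algebraic}. Part (1) constrains the tropicalization of every subvariety of every $\cA_g[m]$. For example, $c(\psi)\le g^2/4$ always holds. So in codimension greater than $g^2/4$, a tropical cycle is algebraic if and only if it is cut out by a piecewise polynomial. In codimension exactly $g^2/4$ we find cusp forms on $\GL_g$, and for these the lifting problem has a complete answer.

\begin{maincorollary}\label{cor:cusp}
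Let $g=2n$ and $c=n^2$. Let $\pi$ be a unitary cuspidal representation of $\GL_g(\A)$ with $E(\pi)=\{\pm\frac32,\pm\frac72,\dots,\pm(g-\frac12)\}$. Then $\pi$ contributes a summand $I_\pi=\Ind(\pi_f|\det|^{-1/2})$ to $H^{c,c}$, induced from the Siegel parabolic, and $I_\pi\cap\Alg^c=I_\pi\cap\Hdg^c$. This space is nonzero if and only if
\[\pi\text{ is symplectic}\quad\text{and}\quad L(\tfrac12,\pi)\ne0.\]
In that case it is the unique irreducible subrepresentation of $I_\pi$.
\end{maincorollary}

\bigskip
\noindent{\bf Piecewise polynomials.}
Return to general $X$. The authors of \cite{ABBCV} propose the study of the ring $\PP^*(X^{\trop})$ and its map to the logarithmic Chow ring of $X$. Let $\Phi$ be the resulting map to $\varinjlim_\Sigma H^{2*}(\ov X{}^\Sigma;\QQ)$. We determine its kernel on the ideal $\PP^*_{\mathrm{cpt}}(Y)$ of functions whose support lies in $Y$ and is compact up to scaling. In $\QQ$-rank one, this ideal contains everything of positive degree.

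There is a combinatorial intersection number $\langle T,f\rangle$ for $T\in Z^c(Y)$ and $f\in\PP^{d-c}_{\mathrm{cpt}}(Y)$. Let $\mathsf N^{d-c}$ be the space of those $f$ that are orthogonal to $\dv\PP^c(Y)$. By Theorem~\ref{thm:lifting}, such an $f$ defines a linear functional $\gamma(f)$ on $H^{c,c}(Y)$.

\begin{maintheorem}\label{thm:pp}
An element $f\in\PP^{d-c}_{\mathrm{cpt}}(Y)$ satisfies $\Phi(f)=0$ if and only if $f\in\mathsf N^{d-c}$ and $\gamma(f)$ vanishes on $\Hdg^c$. Every functional on $H^{c,c}(Y)$ is of the form $\gamma(f)$. Consequently $\Phi(\mathsf N^{d-c})\cong(\Hdg^c)^\vee$.
\end{maintheorem}

\noindent Thus a central zero of $L(s,\pi)$, for a symplectic $\pi$ as in Corollary~\ref{cor:cusp}, produces additional relations among toric boundary strata.

We stress what is not proved. The Hodge conjecture predicts $\Alg^c=\Hdg^c$. Outside Corollary~\ref{cor:cusp} and the range $c>g^2/4$, we compare only the eigensystems of these spaces, and only when all $k_i=1$. When some $k_i\ge2$, we construct Hodge classes but no algebraic cycles. Also, Theorem~\ref{thm:pp} concerns relations in cohomology and not in the Chow ring.

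\subsection*{History, motivation, and context}

The cohomology of $X^{\trop}$ with constant coefficients computes weight zero compactly supported cohomology. It is the subject of \cite{ABBCV} and \cite{BCGP}; for recent related progress see \cite{PP,Den}. Cycles of positive codimension lead instead to the coefficients $\bigwedge^c\cU^\vee$.

{\bf Tropical cycles.} Tropicalization of cycles on toroidal embeddings is due to Ulirsch \cite{Uli} and Gross \cite{Gro}, and builds on the Minkowski weights of Fulton--Sturmfels \cite{FS}. The groups $H^{c,c}(Y)$ are tropical cohomology groups in the sense of \cite{IKMZ}. The surjectivity in Theorem~\ref{thm:lifting} is a tropical Hodge theorem; Amini--Piquerez \cite{AP} prove one for a class of smooth projective tropical varieties. Separating weights by a power map is a device from toric geometry, used for instance by Totaro \cite{Tot}. For piecewise polynomials we refer to \cite{Bri,MPS}. The relations among them are known for toric varieties \cite{Bri} and for $\ov{\mathcal M}_{0,n}$ \cite{PRSS}.

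{\bf Automorphic forms.} The description of boundary cohomology by constant terms goes back to Harder and Schwermer, and its Hodge theory was developed by Harris--Zucker \cite{HZ}. For $g=2$, the classes in Corollary~\ref{cor:cusp} are Saito--Kurokawa classes. The role of the central value there is classical \cite{Sch}, and Weissauer \cite{Wei} described the Picard group by means of Humbert surfaces. Local obstructions for Heegner divisors at cusps were studied by Bruinier--Freitag \cite{BF}.

The closest precursor of Corollary~\ref{cor:cusp} is the theorem of Friedberg--Jacquet \cite{FJ} on periods over $\GL_n\times\GL_n$. Ginzburg--Rallis--Soudry \cite{GRS99} relate those periods to periods of residual Eisenstein series over $\Sp_{2n}\times\Sp_{2n}$. In our language, these results concern the tropicalization of the Hecke translates of $\cA_n\times\cA_n$. Corollary~\ref{cor:cusp} says that all subvarieties of the same codimension obey the same criterion. Our algebraic cycles are Noether--Lefschetz cycles of this kind, and we detect them using \cite{FJ} and a theorem of Sun \cite{Sun}. See \cite{Yao} for other recent work on such cycles, and \cite{CPT} for low degree cohomology of compactifications of $\cA_g$ at level one.

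The notation for $\psi$ is Arthur's, and the condition on central values is the one suggested by M\oe glin's work on the residual spectrum \cite{Moe}. We prove the case we need directly from \cite{MW89,Fra}, without Arthur's classification. The passage from residual representations to nonzero classes follows Rohlfs--Speh \cite{RS}.

\part{Tropical cycles on locally symmetric varieties}

\section{Tropical cycles and their classes}\label{sec:classes}

In this part, cohomology has rational coefficients. All constructions are disjoint unions over the orbits of boundary components $F$ with $\dim U(F)=d$, and we write as though there were one orbit. Put $U=U(F)$, $C=C(F)$, $U_\ZZ=\Gamma\cap U$ and $\ov\Gamma=\ov\Gamma_F$. Then $D=U+iC$, and the stabilizer $\Gamma_F$ is an extension of $\ov\Gamma$ by $U_\ZZ$. It acts by affine maps $z\mapsto\gamma z+b$, with $b\in\frac1eU_\ZZ$ for a fixed integer $e$. The group $\ov\Gamma$ acts freely and properly on $C/\RR_{>0}$. See \cite[Chapter III]{AMRT}.

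\subsection{Interior fans}

An \emph{interior fan} is a $\ov\Gamma$-invariant simplicial rational fan $\Delta$ with support $C\cup\{0\}$ that is locally finite on $C$. Interior fans exist, because $Y/\RR_{>0}$ is an open subset of a finite rational polyhedral complex and so has a locally finite rational triangulation. An interior fan and a second fan, interior or admissible, have a common interior refinement: intersect their cones and subdivide barycentrically.

\begin{definition}
A \emph{tropical cycle} of codimension $c$ is a $\ov\Gamma$-invariant $\QQ$-valued function on the $(d-c)$-dimensional cones of an interior fan, satisfying the balancing condition of \cite{FS} around each nonzero cone of dimension $d-c-1$. Cycles related by refinement are identified.

The space $\PP^k(Y)$ consists of the continuous invariant functions on $C$ that restrict to a rational homogeneous polynomial of degree $k$ on each cone of some interior fan.
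\end{definition}

\subsection{A toric neighborhood of the cusp}

Let $\mathbb T=U_\CC/U_\ZZ$, and let $\mathbb T_\Delta$ be the toric variety of an interior fan. For $\sigma\ne0$, the closure $V(\sigma)$ of the orbit $O(\sigma)$ is complete. The union of $D/U_\ZZ$ and $\mathbb T_\Delta\setminus\mathbb T$ is open in $\mathbb T_\Delta$, and $\ov\Gamma$ acts freely and properly on it. The quotient is a rational homology manifold
\[M=B\sqcup Z,\qquad B=\Gamma_F\backslash D,\qquad Z=\ov\Gamma\backslash(\mathbb T_\Delta\setminus\mathbb T).\]

Fix an integer $\kappa>1$ with $\kappa\equiv1\pmod e$. Then $z\mapsto\kappa z$ induces a finite self-map $\theta$ of $M$ preserving every stratum. A subscript $j$ on a homology or cohomology group denotes the generalized eigenspace of $\theta$ for $\kappa^j$. We call it the part of \emph{weight} $j$.

\begin{lemma}\label{lem:weights}\mbox{}
\begin{enumerate}
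\item $H^{2c}(B)_c=H^{c,c}(Y)$.
\item The $V(\sigma)$ with $\dim\sigma=d-c$ span $H_{2c}(M)_c$. Integration over them identifies $H^{2c}(M)_c$ with the space of tropical cycles of codimension $c$ on $\Delta$.
\item $H^{2c+1}(M,B)_c=0$, and every element of $H^{2c}(M,B)_c$ is the class of a locally finite linear combination of the $V(\sigma)$ with $\dim\sigma=c$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The map $B\to Y$ is a bundle of compact tori. The term $H^i(Y;\bigwedge^j\cU^\vee)$ of its Leray spectral sequence has weight $j$, so the sequence degenerates and splits by weight.

(2) We first show that $H_*(M,Z)=0$. The maps $x+iy\mapsto x+ity$, for $t\ge1$, extend to a semiflow on $M$ preserving $Z$. A compact subset of $M$ is covered by the images of finitely many compact sets, each lying in a set
\[P_\sigma=\{|\chi^u|\le1\text{ for all }u\in\sigma^\vee\},\qquad\dim\sigma=d,\]
and avoiding the compact torus. For $u$ in the interior of $\sigma^\vee$, we have $|\chi^u|\le1-\epsilon$ on such a piece, and $|\chi^u|\le(1-\epsilon)^t$ on its image at time $t$. The set $P_\sigma$ is compact, and the zero locus of $\chi^u$ in it lies over $Z$. So the semiflow carries any compact set into any given neighborhood of $Z$. Taking a neighborhood that deformation retracts to $Z$ proves the claim.

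Now filter $Z$ by the dimension of the orbits. An orbit $O$ of dimension $a$ contributes $H_k^{\mathrm{BM}}(O)$ for $a\le k\le2a$, with weight $k-a$. Therefore $H_{2c}(Z)_c$ is the cokernel of
\[\bigoplus_{\dim O=c+1}H^1(O)\longrightarrow\bigoplus_{\dim O=c}\QQ,\]
the map sending a character to its divisor. A functional on the target kills the image exactly when it is balanced.

(3) Use the same filtration for cohomology with supports in $Z$. A cone $\sigma$ of dimension $a\ge1$ contributes $H^{k-2a}(O(\sigma))$ to $H^k(M,B)$, with weight $a+(k-2a)=k-a$. In weight $c$ we get $a=k-c$, and the contribution is $H^{2c-k}(O(\sigma))$. It vanishes for $k=2c+1$. For $k=2c$ it is spanned by the class of $V(\sigma)$.
\end{proof}

\subsection{The class of a tropical cycle}

\begin{definition}
The \emph{class} $[T]$ of a tropical cycle $T$ on $\Delta$ is its image under the restriction map $H^{2c}(M)_c\to H^{2c}(B)_c=H^{c,c}(Y)$.
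\end{definition}

A refinement of $\Delta$ induces a modification of $M$ that commutes with $\theta$ and is the identity on $B$. By the projection formula, pullback along it is refinement of tropical cycles. So $[T]$ is well defined.

Let $f\in\PP^k(Y)$ with $k\ge1$. After subdividing, we may assume that $\Delta$ induces a simplicial complex structure on $Y/\RR_{>0}$. Each vertex has a Courant function, which is linear on cones and vanishes on all other rays. Then $f$ is a locally finite sum of monomials in Courant functions. Replacing these by the corresponding boundary divisors gives the usual class $\mathrm{cl}(f)\in H^{2k}(M,B)$, as in \cite{Bri}. It has weight $k$, since $\theta^*$ multiplies each boundary divisor by $\kappa$. For $k=c$, we let $\dv f$ be the tropical cycle given by its image in $H^{2c}(M)_c$.

\begin{proposition}\label{prop:exact}
The sequence $\PP^c(Y)\to Z^c(Y)\to H^{c,c}(Y)\to0$ is exact.
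\end{proposition}

\begin{proof}
Take the weight $c$ part of the long exact sequence of the pair $(M,B)$ and apply Lemma~\ref{lem:weights}. The class of $V(\sigma)$ is a nonzero multiple of the class of the squarefree monomial attached to $\sigma$. Hence every element of $H^{2c}(M,B)_c$ is of the form $\mathrm{cl}(f)$.
\end{proof}

\section{Lifting and relations}\label{sec:lifting}

\subsection{Tropicalization of cohomology classes}

Let $\Sigma$ be an admissible collection for which $\ov X{}^\Sigma$ is smooth and projective with simple normal crossings boundary. An interior fan $\Delta$ refining $\Sigma$ gives a map $p\colon M\to\ov X{}^\Sigma$ extending $B\to X$. For $\alpha\in H^{2c}(\ov X{}^\Sigma)$, set
\[(\trop\alpha)(\sigma)=\int_{V(\sigma)}p^*\alpha.\]
By Lemma~\ref{lem:weights}(2), this is the tropical cycle given by the weight $c$ component of $p^*\alpha$. Therefore
\begin{equation}\label{eq:comparison}
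[\trop\alpha]\ \text{ is the weight $c$ component of }\ \alpha|_B.
\end{equation}

If $W\subset X$ is a subvariety and $\Sigma$ is fine enough, then the closure of $W$ meets the strata properly. The weights of its class are then the tropical multiplicities of $W$ \cite{Uli,Gro}. Conversely, by the moving lemma, every algebraic class is represented by a cycle that meets the strata properly. So algebraic classes and algebraic cycles on $X$ have the same tropicalizations.

Let $f\in\PP^k_{\mathrm{cpt}}(Y)$ with $k\ge1$. It is a polynomial in finitely many Courant functions. A cone of $\Sigma$ meets only finitely many translates of a given cone of $\Delta$ away from the origin \cite[II.4.9]{AMRT}. Hence these functions, extended by zero, are linear on the cones of some refinement of $\Sigma$. Thus $f\in\PP^k(X^{\trop})$, and the algebraic class $\Phi(f)$ pulls back to $\mathrm{cl}(f)$. In particular $\trop\Phi(f)=\dv f$ when $k=c$.

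\begin{proof}[Proof of Theorem~\ref{thm:lifting}]
The exact sequence is Proposition~\ref{prop:exact}.

(1) Suppose $[T]=[\trop\alpha]$, so that $T=\trop\alpha+\dv f$. Given a compact set $K\subset Y$, let $f'$ be the sum of those monomials of $f$ whose support meets a compact neighborhood of $K$. The weight of $\dv f$ on a cone depends only on the germ of $f$ along that cone. So $T$ agrees with $\trop(\alpha+\Phi(f'))$ near $K$. The class $\alpha+\Phi(f')$ is algebraic, or Hodge, if $\alpha$ is.

For the converse, it suffices to find a compact $K$ such that every tropical cycle $T'$ vanishing near $K$ has class zero. The space $B$ has finite-dimensional homology. Choose cycles representing a basis of $H_{2c}(B)_c$, and let $K$ be the image in $Y$ of these cycles and of chains witnessing that $\theta$ multiplies their classes by $\kappa^c$. Let $Z_K\subset Z$ be the union of the orbits of the cones that meet $K$. It is closed and stable under $\theta$. The semiflow carries all our chains into arbitrarily small neighborhoods of $Z_K$. So the image of $H_{2c}(B)_c$ in $H_{2c}(M)$ comes from $H_{2c}(Z_K)_c$. As in Lemma~\ref{lem:weights}(2), that group is spanned by the $V(\sigma)$ with $\sigma$ meeting $K$, and $T'$ vanishes on these.

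(2) By semisimplicity, $H^{2c}(\ov X{}^\Sigma)$ is the direct sum of the Hodge classes and a Hodge substructure without Hodge classes. Integration over an algebraic cycle kills the second summand. So $\Hdg^c$ consists of the classes $[\trop\alpha]$ for \emph{all} $\alpha$.

By the decomposition theorem, the image of $H^{2c}(\ov X{}^\Sigma)$ in $H^{2c}(X)$ is the image of the intersection cohomology of the Baily--Borel compactification. By the theorem of Looijenga and Saper--Stern \cite{Loo,SS}, the latter is the $L^2$-cohomology of $X$. It is finite-dimensional, and so is represented by square-integrable harmonic forms. Finally, a closed form on $B$ is cohomologous to its average over the torus fibers, which is its constant term. Now apply \eqref{eq:comparison}.
\end{proof}

\subsection{Relations among piecewise polynomials}

For $f\in\PP^{d-c}_{\mathrm{cpt}}(Y)$, the class $\mathrm{cl}(f)$ has compact support. For $T\in H^{2c}(M)_c$, put
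\[\langle T,f\rangle=\int_MT\cup\mathrm{cl}(f).\]
This is a finite computation in toric intersection theory. Classes of weight other than $c$ pair to zero with $\mathrm{cl}(f)$, because $H^{2d}_c(M)$ has weight $d$. The projection formula therefore gives
\begin{equation}\label{eq:pairing}
\int_{\ov X{}^\Sigma}\alpha\cup\Phi(f)=\langle\trop\alpha,f\rangle.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:pp}]
By Poincar\'e duality, $\Phi(f)=0$ if and only if \eqref{eq:pairing} vanishes for all $\Sigma$ and $\alpha$. Suppose it does. Taking $\alpha=\Phi(f')$ gives $\langle\dv f',f\rangle=0$ for $f'\in\PP^c_{\mathrm{cpt}}(Y)$. The same follows for all $f'\in\PP^c(Y)$, since only finitely many monomials of $f'$ meet the support of $f$. So $f\in\mathsf N^{d-c}$. For such $f$, the right side of \eqref{eq:pairing} is the value of $\gamma(f)$ on $[\trop\alpha]$. This proves the first claim.

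A functional on $H^{c,c}(Y)$ is an element of $H_{2c}(B)_c$. By Lemma~\ref{lem:weights}(2), its image in $H_{2c}(M)$ is a finite combination of the $V(\sigma)$. This combination is Poincar\'e dual to $\mathrm{cl}(f)$ for a finite combination $f$ of squarefree monomials. Then $f\in\mathsf N^{d-c}$, and $\gamma(f)$ is the given functional.
\end{proof}

\part{Cycles on moduli spaces of abelian varieties}

\section{Constraints from square-integrability}\label{sec:necessary}

\subsection{Setup}

Let $G=\Sp_{2g}$, with complex Lie algebra $\fg$ and maximal compact subgroup $K_\infty\subset G(\RR)$. Let $P$ be the Siegel parabolic and $\cH_g$ the Siegel space. At level $m$,
\[X=G(\QQ)\backslash\cH_g\times G(\A_f)/K(m),\qquad B=P(\QQ)\backslash\cH_g\times G(\A_f)/K(m).\]
In the limit over $m$, restriction from $X$ to $B$ is $G(\A_f)$-equivariant. The square-integrable harmonic forms are the $(\fg,K_\infty)$-cohomology of the discrete spectrum \cite{BG}. So $\Hdg^c$ is a semisimple representation of $G(\A_f)$, and $\Alg^c$ is a subrepresentation. Parabolic induction is normalized, and $L$-functions include their archimedean factors.

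A \emph{letter} is a pair $(\tau,x)$, standing for $\tau|\det|^x$, where $\tau$ is a cuspidal representation of some $\GL_n(\A)$ that is trivial on the central $\RR_{>0}$. We call $x$ its \emph{exponent}. A \emph{word} is a sequence of letters, that is, a cuspidal representation of a standard Levi subgroup of $\GL_g\subset G$. A word \emph{occurs} in an automorphic form on $G$ or $\GL_g$ if the corresponding cuspidal component of the normalized constant term is nonzero. Polynomial factors in the $\log|\det|$ are allowed. A \emph{segment} is a word
\[(\tau,x)(\tau,x+1)\cdots(\tau,x+k-1),\]
and its \emph{midpoint} is $x+(k-1)/2$. We consider only forms with a single cuspidal support, and we use the following results.

\begin{enumerate}[(F1),leftmargin=*]
\item\label{F1} \emph{Langlands' criterion} \cite[I.4.11]{MW95}. A form on $G$ with cuspidal support in $\GL_g$ is square-integrable if and only if, in every word that occurs, all initial sums $n_1x_1+\dots+n_jx_j$ are negative. The analogous criterion holds for $\GL_N$ modulo the center.

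\item\label{F2} \emph{M\oe glin--Waldspurger} \cite{MW89}. Up to twist, the discrete spectrum of $\GL_N$ consists of one Speh representation for each segment. An Eisenstein series induced from Speh representations with pairwise nonisomorphic $\tau$ is holomorphic on the closed positive chamber. The normalized local intertwining operators are holomorphic and nonzero there. Suppose two segments have $\tau_v$ and $\tau'_v$ tempered, and that the real interval spanned by the exponents of one contains that of the other. Then the product of the two local Speh representations is irreducible \cite[I.9]{MW89}.

\item\label{F3} \emph{Franke's filtration} \cite[Theorem 14]{Fra}, combined with \ref{F2}. Let $f\ne0$ be a form on $\GL_N$ whose letters are pairwise distinct and have real exponents. Then the letters can be partitioned into segments so that every concatenation of these segments in weakly decreasing order of midpoints occurs in $f$. (Take a nonzero component of the leading term of $f$ in the filtration. Segments with equal midpoints are interchanged by unitary intertwining operators.)

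\item\label{F4} \emph{Normalization of intertwining operators} \cite{Sha}. For self-dual letters, the operator on $G$ attached to a signed permutation $w$ is $r_wR(w)$, where $r_w=\prod r_\alpha$ over the positive reduced roots $\alpha$ inverted by $w$. Up to $\varepsilon$-factors,
\[r_{e\pm e'}=\frac{L(x\pm x',\tau\times\tau')}{L(1+x\pm x',\tau\times\tau')},\qquad r_e=\frac{L(x,\tau)\,L(2x,\tau,\wedge^2)}{L(1+x,\tau)\,L(1+2x,\tau,\wedge^2)}.\]
Here $e,e'$ are the coordinates of the letters $(\tau,x),(\tau',x')$. The operators $R(w)$ satisfy the cocycle relation. If the $\tau$ are tempered, they are holomorphic and nonzero when the inverted roots have nonnegative real part. For real $s\ge1$, these $L$-functions are finite and nonzero, apart from simple poles at $s=1$ when $\tau\cong\tau'$, when $\tau=\one$, and when $\tau$ is symplectic, respectively.
\end{enumerate}

\subsection{The words of a square-integrable form}

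\begin{lemma}\label{lem:negative}
Let $\varphi$ generate an irreducible square-integrable automorphic representation of $G$, with the infinitesimal character of the trivial representation, and suppose $\varphi_P\ne0$. In every word occurring in $\varphi$, the letters are distinct and have exponents in $\frac12\ZZ_{<0}$. Each $\tau$ is self-dual and everywhere tempered, and it is symplectic if $x\notin\ZZ$.
\end{lemma}

\begin{proof}
As $(\tau,x)$ runs over the letters of a word and $p$ over $E(\tau)$,
\begin{equation}\label{eq:regular}
\text{the numbers }\pm(x+p)\text{ are }\pm1,\dots,\pm g,\text{ each taken once.}
\end{equation}
So $x$ is real, and $\tau$ is a twist of a regular algebraic representation. By Clozel's purity lemma \cite[Lemme 4.9]{Clo}, $\tau_\infty$ is tempered and $E(\tau)=-E(\tau)$. Then \eqref{eq:regular} shows that $x\in\frac12\ZZ\setminus\{0\}$, and that two letters in the word never have both the same $E(\tau)$ and the same $|x|$.

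Suppose an occurring word contains adjacent letters $(\tau',x')(\tau,x)$ with $x'<0<x$. We claim that the word with these letters interchanged also occurs. If not, the corresponding component of the constant term is square-integrable modulo the center on the block containing the two letters. By \ref{F2}, $\tau\cong\tau'$ and $x-x'=1$. Then $x=\frac12=-x'$, which we have excluded. So the leftmost letter with positive exponent, if there is one, can be moved to the front. This contradicts \ref{F1}.

The Satake parameters of $\varphi$ are those of the isobaric sum of $\one$ and the $\tau|\cdot|^x\boxplus\tau^\vee|\cdot|^{-x}$. By unitarity they are stable under complex conjugation. By the classification theorem of Jacquet--Shalika \cite{JS}, the set of letters is stable under $(\tau,x)\mapsto(\tau^\vee,x)$. Since $E(\tau^\vee)=E(\tau)$, we get $\tau\cong\tau^\vee$. Temperedness follows from \cite{Car} and base change.

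If $x\notin\ZZ$, the parameter of $\tau_\infty$ is a sum of distinct irreducible symplectic representations, so it is not orthogonal. A self-dual $\tau$ that is not symplectic is a transfer from a group with orthogonal dual group, compatibly with the archimedean place \cite{GRS11,CPSS}. Hence $\tau$ is symplectic.
\end{proof}

Call a set of letters with negative exponents \emph{standard} if, whenever it contains a letter $(\tau,x)$ other than $(\tau,-\frac12)$ or $(\one,-1)$, it also contains $(\tau,x+1)$. Such a set is a disjoint union of segments
\begin{equation}\label{eq:strings}
S_0=(\one,-h)\cdots(\one,-1),\qquad S_i=(\pi_i,\tfrac12-k_i)\cdots(\pi_i,-\tfrac12),
\end{equation}
which we call its \emph{strings}. The string $S_0$ is empty if $h=0$.

In the next two lemmas, $\varphi$ is any nonzero form on a symplectic group with regular integral infinitesimal character whose words satisfy the conclusions of Lemma~\ref{lem:negative}. All these words have the same set of letters. Restricting a suitable translate of $\varphi_P$ to the Levi subgroup gives a nonzero form $f$ on a general linear group, whose words occur in $\varphi$.

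\begin{lemma}\label{lem:crossing}
Suppose every word of $\varphi$ is a shuffle of one letter $\ell=(\tau,x)$ and the strings of a nonempty standard set that contains neither of $(\tau,x\pm1)$. Suppose also that $x\le-1$ or $h=0$. Then some word of $\varphi$ does not begin with $\ell$.
\end{lemma}

\begin{proof}
Suppose all words begin with $\ell$, and apply \ref{F3} to $f$. The partition must consist of $\ell$ and the strings, since splitting a string would give a word in which its letters are out of order. So $x$ is greater than the midpoint of each string. By hypothesis, $x$ is at most the last exponent of each string. Thus, if a string has representation $\tau'$ and exponents running from $a$ to $b$, then $a\le x\le b$. Moreover $\tau\not\cong\tau'$: otherwise $x-a$ would be an integer and $\ell$ would belong to the string.

Write $S^1,\dots,S^t$ for the nonempty strings in weakly decreasing order of midpoints. Let $\xi$ be the component of the constant term of $f$ whose blocks have cuspidal supports $\ell,S^1,\dots,S^t$. Only the increasing word occurs in each block. By \ref{F1} and \ref{F2}, $\xi$ lies in the representation induced from $\ell$ and the Speh representations of the $S^j$, up to polynomial factors in the $\log|\det|$. By \ref{F2}, the corresponding derivative of an Eisenstein series, $E(\xi)$, is defined. All words of $f-E(\xi)$ are shuffles of $\ell$ and the strings, and $\ell S^1\cdots S^t$ does not occur. So $f=E(\xi)$ by \ref{F3}.

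The intertwining operator moving $\ell$ past a string has normalizing factor
\[L(x-b,\tau\times\tau')/L(1+x-a,\tau\times\tau').\]
This is finite and nonzero, because $x-b\le0$, $1+x-a\ge1$ and $\tau\not\cong\tau'$. The normalized local operators are holomorphic and nonzero, and act between irreducible representations, by \ref{F2}. So the operator is holomorphic and invertible at our point. It follows that $S^1\cdots S^t\ell$ occurs in $E(\xi)=f$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:shape}
The letters of $\varphi$ form a standard set, and every word of $\varphi$ is a shuffle of its strings. Moreover $L(\frac12,\pi_i)\ne0$ whenever $k_i>h$.
\end{lemma}

\begin{proof}
We use induction on the number of letters. Suppose there is one letter $(\tau,x)$. By \ref{F1}, $\varphi$ is square-integrable, so it is a residue of an Eisenstein series, and $r_e$ has a pole at $-x$. By \ref{F4}, either $(\tau,x)=(\one,-1)$, or $x=-\frac12$ and $L(\frac12,\tau)\ne0$.

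Suppose there are several letters, and let $\ell$ be the first letter of some word. Take the constant term along the maximal parabolic subgroup given by $\ell$, and its $\ell$-component. This gives forms on a smaller symplectic group whose words are the $w$ such that $\ell w$ occurs in $\varphi$. By induction, the letters other than $\ell$ satisfy the lemma.

Suppose the set of all letters is not standard. Then $\ell=(\tau,x)$ is the letter at which the definition fails, so $x\le-1$ and $(\tau,x+1)$ is absent. The letter $(\tau,x-1)$ is also absent, since the remaining letters form a standard set. Removing a letter other than $\ell$ cannot give a standard set, so every word begins with $\ell$. This contradicts Lemma~\ref{lem:crossing}. Hence the set is standard. The first letter of a word must then begin a string, so every word is a shuffle of the strings.

Now let $k_i>h$. If $k_i>h+1$, or if some word begins with a letter outside $S_i$, then the inequality survives the removal of a first letter, and induction gives $L(\frac12,\pi_i)\ne0$. Otherwise $k_i=h+1$ and every word begins in $S_i$. If $h\ge1$, then $S_0$ and $S_i$ have the same midpoint $-(h+1)/2$, and \ref{F3} gives a word in which $S_0$ precedes $S_i$. If $h=0$, then $S_i$ is a single letter and Lemma~\ref{lem:crossing} applies. Both cases are contradictions.
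\end{proof}

\begin{proposition}\label{prop:necessary}
Let $\omega$ be a square-integrable harmonic form on $X$ that is a Hecke eigenform, and suppose $\omega_P\ne0$. Then its eigensystem is that of an unobstructed parameter $\psi$, and its class in $H^*(B)$ has weight $c(\psi)$.
\end{proposition}

\begin{proof}
We may assume that the coefficients of $\omega$ lie in one irreducible representation with a single cuspidal support; the eigensystem determines $\psi$ by \cite{JS}. The representation has the infinitesimal character of the trivial representation, by Wigner's lemma. Lemmas~\ref{lem:negative} and~\ref{lem:shape} give $h$, the $\pi_i$ and the $k_i$, and \eqref{eq:regular} is the partition condition.

The scalar $t\in\RR_{>0}$ in $\GL_g(\RR)$ acts on $\cH_g$ by $z\mapsto t^2z$. The form $\omega_P$ is a generalized eigenvector for it, with eigenvalue
\[\delta_P^{1/2}(t)\cdot t^{-h(h+1)/2-\sum n_ik_i^2/2}=t^{2c(\psi)}.\]
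Taking $t^2=\kappa$ gives the weight.
\end{proof}

With Theorem~\ref{thm:lifting}(2), this proves one inclusion in Theorem~\ref{thm:siegel}(1).

\section{Construction of Hodge classes}\label{sec:hodge}

Fix an unobstructed parameter $\psi$, with strings \eqref{eq:strings}, and let $c=c(\psi)$. Change the signs of all the exponents, and arrange the letters in weakly decreasing order of exponents. Call this word $\Lambda$. The induced representation $I(\Lambda)$ of $G(\A)$ is a standard module at every place. Let $\Pi$ be the product of the local Langlands quotients.

\begin{lemma}\label{lem:residue}
The representation $\Pi$ occurs in the discrete spectrum. It does so in such a way that, for some $w$ with $w\Lambda$ a shuffle of the strings, the $w\Lambda$-component of the constant term identifies $\Pi$ with the image of $R(w)\colon I(\Lambda)\to I(w\Lambda)$.
\end{lemma}

\begin{proof}
Central zeros with $k_i\le h$ may cancel poles of the Eisenstein series, so we take a leading coefficient along a curve. Let $e_{0,b}$ be the coordinate of the letter $(\one,b)$, and $e_{i,j}$ that of $(\pi_i,j-\frac12)$. Put $e_{0,0}=0$. Let $o_i$ be the order of vanishing of $L(s,\pi_i)$ at $\frac12$. By \ref{F4}, the zeros and poles of the $r_\alpha$ at $\Lambda$ come from the following factors only:
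\begin{enumerate}[(a)]
\item a simple pole for each of the roots $e_{0,b}-e_{0,b-1}$ and $e_{i,j+1}-e_{i,j}$;
\item a simple pole of the exterior square $L$-function for each $e_{i,1}$;
\item a zero of order $o_i$ for $e_{i,j}-e_{0,j-1}$ when $j\le\min(k_i,h+1)$, and for $e_{0,j}-e_{i,j}$ when $j\le\min(k_i,h)$.
\end{enumerate}
For a large integer $\nu$, let $\lambda(t)$ be the curve through $\Lambda$ with coordinates
\[e_{0,b}=b(1+t^\nu),\qquad e_{i,j}=(j-\tfrac12)(1+t^\nu)+t.\]
Along it, a factor of type (a), (b) or (c) has order $-\nu$, $-1$ or $o_i$ respectively.

A signed permutation $w$ corresponds to a chamber of vectors $y$, by the rule that $w$ inverts a positive root $\alpha$ if and only if $\alpha(y)>0$. In $w\Lambda$, the letters appear in decreasing order of $|y|$, and a letter has negative exponent exactly when its coordinate of $y$ is positive.

We determine the $w$ minimizing the order of $r_w(\lambda(t))$. Since $\nu$ is large, such a $w$ inverts every root in (a). That is,
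\[0=y_{0,0}<y_{0,1}<\dots<y_{0,h},\qquad y_{i,1}<\dots<y_{i,k_i}.\]
If $o_i>0$, then $k_i\le h$, and for each $j\le k_i$ at least one of $y_{i,j}>y_{0,j-1}$ and $y_{i,j}<y_{0,j}$ holds. So for every $i$, the factors (b) and (c) with index $i$ have total order at least $o_ik_i-1$. Equality forces $y_{i,1}>0$. Equality is attained for all $i$ at once by taking all $y_{i,j}>y_{0,h}$. Thus for every minimizing $w$, the word $w\Lambda$ is a shuffle of the strings.

Let $m_0$ be the minimal order. For a flat section $\xi$, all cuspidal components of $t^{-m_0}E(\xi,\lambda(t))$ are holomorphic at $t=0$. Hence so is the function itself \cite[I.4.10]{MW95}. Its value at $t=0$ defines an equivariant map from $I(\Lambda)$ to automorphic forms. The $w\Lambda$-component of this map is a nonzero multiple of $R(w)$ if $w$ is minimizing, and is zero otherwise. By \ref{F1}, the image is square-integrable. It is therefore a nonzero semisimple quotient of $I(\Lambda)$, and so equals $\Pi$.
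\end{proof}

\begin{lemma}\label{lem:arch}
Let $w$ be as in Lemma~\ref{lem:residue}. The $(\fg,K_\infty)$-cohomology of $I_\infty(w\Lambda)$ vanishes in degrees below $2c$, and the map $H^{2c}(\fg,K_\infty;\Pi_\infty)\to H^{2c}(\fg,K_\infty;I_\infty(w\Lambda))$ is nonzero.
\end{lemma}

\begin{proof}
Put $a=(g-h)/2$. The representation $I_\infty(w\Lambda)$ is induced from a twisted discrete series representation of $\GL_2(\RR)^a\times\GL_1(\RR)^h$. A letter $(\pi_i,-x)$ gives one $\GL_2$-block for each positive $p\in E(\pi_i)$. Let $\mu$ be the weight with entries $(x+p,x-p)$ on this block, and entry $b$ on the block of $(\one,-b)$. By \cite[III.3.3]{BW}, the cohomology vanishes below degree $n_-+a$, where $n_-$ counts the roots of the unipotent radical that are negative on $\mu$.

We count using the partition condition, which gives $|p-p'|>x+x'$ for $p\ne p'$, and $p>x+h$. Each $\GL_2$-block contributes $1$. A pair of $\GL_2$-blocks contributes $4$ if $p\ne p'$. It contributes $2$ if $p=p'$, because the letters of a string are in order. A $\GL_2$-block and a $\GL_1$-block contribute $2$. The $\GL_1$-blocks alone contribute nothing. Therefore
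\[n_-+a=2a+4\binom a2-\sum_in_i\binom{k_i}2+2ah=2a^2+a+2ah-\sum_i\frac{n_ik_i^2}2=2c.\]

Let $w_0$ be the longest element. Composing $\Pi_\infty\to I_\infty(w\Lambda)$ with $R(w_0w^{-1})$ gives the inclusion of the Langlands submodule in $I_\infty(w_0\Lambda)$. It suffices to show that this inclusion is nonzero on $H^{2c}$. This is the local result used in \cite{RS}, and we recall the reason. By \cite[Theorem 6.16]{VZ}, $\Pi_\infty$ is the module $A_{\mathfrak q}$ with Levi subgroup
\[\Sp_{2h}(\RR)\times\prod_iU(k_i,k_i)^{n_i/2},\]
for which $\dim(\mathfrak u\cap\mathfrak p)=2c$. The inclusion is cohomologically induced from the inclusion of the constants in a spherical principal series of this group. Cohomological induction shifts relative Lie algebra cohomology by $\dim(\mathfrak u\cap\mathfrak p)$ \cite[Theorem 6.3.4]{Vog}, and the inclusion of the constants is injective on $H^0$.
\end{proof}

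\begin{proposition}\label{prop:hodge}
The eigensystem of $\psi$ occurs in $\Hdg^{c(\psi)}$.
\end{proposition}

\begin{proof}
Let $Q\subset P$ be the parabolic subgroup of $w\Lambda$, and let $\mathfrak a_Q$ be the Lie algebra of the split center of its Levi subgroup. By \cite[III.3.3]{BW}, the cohomology of $I(w\Lambda)$ is the tensor product of $\bigwedge^*\mathfrak a_Q^\vee$ and an induced space of cuspidal cohomology of the Levi subgroup. The part with $\bigwedge^0\mathfrak a_Q^\vee$ injects into the cohomology of $Q(\QQ)\backslash\cH_g\times G(\A_f)$ \cite{Bor}, and distinct words give independent subspaces.

By the vanishing in Lemma~\ref{lem:arch}, all of degree $2c$ lies in that part. So Lemmas~\ref{lem:residue} and~\ref{lem:arch} give a square-integrable harmonic $2c$-form, with the eigensystem of $\psi$, whose class is nonzero on this space. The map from this space to $X$ factors through $B$, so the class is nonzero on $B$. It has weight $c$ by Proposition~\ref{prop:necessary}. Now apply Theorem~\ref{thm:lifting}(2).
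\end{proof}

\section{Construction of algebraic cycles}\label{sec:algebraic}

Now let $\psi$ be unobstructed with all $k_i=1$. Put $a=\sum n_i/2$, so that $g=2a+h$ and $c=c(\psi)=a(g-a)$. We use the following result, which combines \cite{FJ} with the nonvanishing theorem of \cite[\S5]{Sun}; see \cite[\S6]{GR}.

\begin{enumerate}[(F1),leftmargin=*,start=5]
\item\label{F5} Let $\pi$ be a symplectic cuspidal representation of $\GL_{2n}(\A)$, a twist of which by a power of $|\det|$ has cohomology with coefficients in the irreducible algebraic representation $\mathsf F$. Suppose there is a nonzero $(\GL_n\times\GL_n)$-map $\mathsf F\to\det^{j_1}\otimes\det^{j_2}$, and that $L(\frac12+\frac{j_1-j_2}2,\pi)\ne0$. Then integration over the adelic locally symmetric space of $\GL_n\times\GL_n$, using this map, is nonzero on the $\pi$-part of the cuspidal cohomology in degree $n^2+n-1$.
\end{enumerate}

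\subsection{A transversality lemma}

Let $Q=LN$ be the stabilizer of an isotropic flag $W_1\subset\dots\subset W_s$ in $\QQ^{2g}$, with $L=\prod\GL_{n_i}\times\Sp_{2h}$. Let $\iota_0\in L(\QQ)$ be an involution that is trivial in $\Sp_{2h}$ and has two eigenspaces of equal dimension in each $\GL_{n_i}$. Let $Q_0=L_0N_0$ be its centralizer in $Q$, and let $\fn_0\subset\fn$ be the Lie algebras of $N_0\subset N$.

Split the standard representation of $\GL_{n_i}$ into planes indexed by the positive $p\in E(\pi_i)$, each with a basis whose two vectors are exchanged by $\iota_0$. These bases, with a maximal torus of $\Sp_{2h}$, determine a maximal torus of $L$. Let $\mu$ be the weight with entries $(\frac12+p,\frac12-p)$ on the plane $p$ and $(h,\dots,1)$ on $\Sp_{2h}$. It is Weyl conjugate to $(g,\dots,1)$. Write $\fn=\fn_+\oplus\fn_-$ according to the sign of a root on $\mu$.

\begin{lemma}\label{lem:transversal}
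We have $\fn=\fn_0\oplus\fn_-$.
\end{lemma}

\begin{proof}
The involution $\iota_0$ permutes the roots of $\fn$. Write $\mu=\mu'+\mu''$, where $\mu'$ has entries $(p,-p)$ on the planes and is zero elsewhere. Then $\iota_0\mu'=-\mu'$ and $\iota_0\mu''=\mu''$. The numbers $p$ differ from one another by at least $2$ and are at least $h+\frac32$. Hence $|\langle\mu',\alpha\rangle|>|\langle\mu'',\alpha\rangle|$ for every root $\alpha$ of $\fn$ that is moved by $\iota_0$. So exactly one of $\alpha$ and $\iota_0\alpha$ belongs to $\fn_-$.

A fixed root of $\fn$ is the sum of the two coordinates of one plane. It is positive on $\mu$. Its root vector is the symmetric product of the two basis vectors, and so lies in $\fn_0$. The lemma follows.
\end{proof}

By Kostant's theorem \cite{Kos}, the top exterior power of $(\fn/\fn_-)^\vee$ is an extreme weight line of an irreducible $L$-submodule $\mathsf F\subset\bigwedge^{\dim\fn_0}\fn^\vee$ of harmonic cochains. The group $\Sp_{2h}$ acts trivially on $\mathsf F$. Comparing infinitesimal characters shows that
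\[\sigma=\delta_Q^{1/2}\otimes\textstyle\bigotimes_i\pi_i|\det|^{1/2}\]
has cohomology with coefficients in $\mathsf F$. By Lemma~\ref{lem:transversal}, restriction of cochains is a \emph{nonzero} $L_0$-map
\begin{equation}\label{eq:functional}
\mathsf F\longrightarrow\textstyle\bigwedge^{\mathrm{top}}\fn_0^\vee.
\end{equation}
The group $Q_0$ is parabolic in $\Sp_{2a+2h}\times\Sp_{2a}$, with blocks of sizes $n_i/2$ in both factors. So the two factors $\GL_{n_i/2}$ of $L_0$ act on the target of \eqref{eq:functional} by powers of the determinant whose exponents differ by $2h$.

\subsection{Noether--Lefschetz cycles near the boundary}

Let $\cS$ be the conjugacy class of $\iota_0$ in $G$, a closed subvariety. For $\iota\in\cS(\QQ)$, the fixed locus $D_\iota\cong\cH_a\times\cH_{g-a}$ has codimension $c$ in $\cH_g$. Let $\phi$ be a locally constant, compactly supported, $\QQ$-valued function on $\cS(\A_f)$. The sums
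\[Z(\phi)=\sum_{\iota\in\cS(\QQ)}\phi(q^{-1}\iota q)\,D_\iota\qquad\text{on }\cH_g\times\{q\},\quad q\in G(\A_f),\]
descend at a suitable level to a finite combination of Shimura subvarieties of $X$.

Let $B_Q$ be the space $Q(\QQ)\backslash\cH_g\times Q(\A_f)$ at that level. Let $Z_Q(\phi)$ be the cycle on $B_Q$ formed by the terms with $\iota\in Q(\QQ)$. Such an $\iota$ is conjugate under $N(\QQ)$ to an element of $L$. So $Z_Q(\phi)$ is invariant under the geodesic action of the split center $A$ of $L$, and descends to the Borel--Serre face $B_Q/A$.

\begin{lemma}\label{lem:face}
The cycles $Z(\phi)$ and $Z_Q(\phi)$ have the same class in $H^{2c}(B_Q)$.
\end{lemma}

\begin{proof}
Choose a relatively compact open set $\Omega\subset B_Q$ whose inclusion is a homotopy equivalence. A point $(z,q)$ determines a Euclidean metric on $\RR^{2g}$ and a lattice $\QQ^{2g}\cap q\widehat\ZZ^{2g}$. Translate $\Omega$ by an element of $A$ that scales lengths on $W_i/W_{i-1}$ by $t_i$, where $t_1\ll\dots\ll t_s\ll1$. On the translate, $W_i$ is spanned by lattice vectors of length $O(t_i)$, while all lattice vectors outside $W_i$ are much longer.

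Suppose $z\in D_\iota$ and $\phi(q^{-1}\iota q)\ne0$. Then $\iota$ is an isometry, and a multiple of $\iota$ by an integer depending only on $\phi$ preserves the lattice. So $\iota$ preserves every $W_i$. Thus the two cycles agree on the translate of $\Omega$.
\end{proof}

\begin{proposition}\label{prop:algebraic}
The eigensystem of $\psi$ occurs in $\Alg^c$.
\end{proposition}

\begin{proof}
The face $B_Q/A$ is a bundle of compact nilmanifolds over the locally symmetric space of $L$. Consider the closed forms $\eta=\eta'\wedge\eta''$ on it obtained as follows. The form $\eta'$ is an $\mathsf F$-valued cuspidal form for $\sigma$, of degree $n_i^2/4+n_i/2-1$ on the $i$-th factor; we regard elements of $\mathsf F$ as forms along the fibers. The form $\eta''$ is a compactly supported form of top degree on the factor belonging to $\Sp_{2h}$, with nonzero integral. These forms decrease rapidly, so they define compactly supported classes \cite{Bor}, of degree complementary to $2c$.

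Poincar\'e duality on the face is $Q(\A_f)$-equivariant up to the character $\delta_Q$. Pairing with the forms $\eta$ therefore gives a $Q(\A_f)$-map
\[\beta\colon\varinjlim H^{2c}(X;\CC)\longrightarrow\sigma_f^\vee\otimes\delta_Q=\delta_Q^{1/2}\otimes\textstyle\bigotimes_i\pi_{i,f}|\det|^{-1/2},\]
with $\Sp_{2h}(\A_f)$ acting trivially on the target. The Poincar\'e dual of $\eta$ is carried by the fiber over a point of the $\Sp_{2h}$-factor. The fundamental groups of that fiber lie in $(\prod\GL_{n_i})N\subset P$. So $\beta$ factors through restriction to $B$.

We claim that $\beta(Z(\phi))\ne0$ for some $\phi$. The variety $\cS\cap Q$ is a disjoint union of finitely many closed $Q$-conjugacy classes. Let $\cO$ be the class of $\iota_0$; its rational points form one $Q(\QQ)$-orbit. We may choose $\phi$ to vanish on the adelic points of the other classes, and to restrict on $\cO(\A_f)$ to the characteristic function of the orbit of $\iota_0$ under any given compact open subgroup of $Q(\A_f)$. At the level of that subgroup, $Z_Q(\phi)$ is the image of $Q_0(\QQ)\backslash D_{\iota_0}\times Q_0(\A_f)$.

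By Lemma~\ref{lem:face}, it suffices to find $\eta$ with nonzero integral over this cycle modulo $A$. Integration along $N_0$ applies the map \eqref{eq:functional}. What remains is the integral of $\eta''$ times a product of integrals as in \ref{F5}, with $|j_1-j_2|=2h$. We have $L(\frac12\pm h,\pi_i)\ne0$: for $h\ge1$ by the Euler product and the functional equation, and for $h=0$ because $\psi$ is unobstructed. So the integral is nonzero for some $\eta$.

One sign has to be checked. In \ref{F5} one divides by connected compact groups at infinity, whereas $\eta$ must be invariant under $\prod O(n_i)$. The maximal compact subgroup of $L_0(\RR)$ meets every component of that group, and it preserves the complex orientation of $D_{\iota_0}$. So averaging over the components does not change the integral. This proves the claim.

By Frobenius reciprocity, the image of the algebraic classes in $\varinjlim H^{2c}(B;\CC)$ has a nonzero map to $\Ind_Q^G(\bigotimes\pi_{i,f}|\det|^{-1/2}\otimes\one)$. So the eigensystem of $\psi$ occurs in this image. By Proposition~\ref{prop:necessary}, it occurs in weight $c(\psi)=c$, and hence in $\Alg^c$ by \eqref{eq:comparison}.
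\end{proof}

This completes the proof of Theorem~\ref{thm:siegel}.

\section{Cusp forms and examples}\label{sec:examples}

\begin{proof}[Proof of Corollary~\ref{cor:cusp}]
Let $\mu$ have entries $\frac12+p$ for $p\in E(\pi)$. It is Weyl conjugate to $(g,\dots,1)$, and exactly $n^2$ roots of $U$ are negative on it. By Kostant's theorem it gives a summand of $\bigwedge^{n^2}U^\vee$, with coefficients in which $\delta_P^{1/2}\otimes\pi|\det|^{-1/2}$ has cohomology. The lowest degree of cuspidal cohomology for $\GL_{2n}$ is $n^2$, and the $O(2n)$-invariant part in that degree has multiplicity one \cite[Lemme 3.14]{Clo}. This gives the summand $I_\pi$.

By \cite{JS}, the only parameter that can have the eigensystem of $I_\pi$ is $\psi=[1]\oplus\pi[2]$. So Theorem~\ref{thm:siegel}(1) gives $I_\pi\cap\Hdg^c=0$ unless $\pi$ is symplectic and $L(\frac12,\pi)\ne0$.

Suppose both conditions hold. A square-integrable form with the eigensystem of $\psi$ and nonzero constant term along $P$ has the single word $(\pi,-\frac12)$. So the $\psi$-part of $\Hdg^c$ lies in $I_\pi$. It is semisimple, and by the Langlands classification $I_\pi$ has a unique irreducible subrepresentation. The $\psi$-part of $\Alg^c$ is nonzero by Theorem~\ref{thm:siegel}(2). Hence both parts equal that subrepresentation.
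\end{proof}

\begin{example}
For $g=2$, the representations in Corollary~\ref{cor:cusp} correspond to newforms of weight $4$, and the symplectic ones are those with trivial character. The newform $f=\eta(z)^4\eta(5z)^4$, where $\eta$ now denotes Dedekind's function, is positive on the imaginary axis. So its central value is nonzero, and it occurs in the tropicalization of a divisor on some $\cA_2[m]$. Its twist by the character of conductor $4$ has root number $-1$. By Theorem~\ref{thm:lifting}, there are tropical divisors whose classes are nonzero and lie in the corresponding $I_\pi$. None of them is algebraic.
\end{example}

\begin{example}
For $g\le3$, all parameters have $k_i=1$, so $\Alg^c$ and $\Hdg^c$ have the same eigensystems for every $c$. For $g=3$, they vanish unless $c=2$. There the eigensystems are those of $[3]\oplus\pi[2]$, where $\pi$ comes from any newform of weight $6$ with trivial character. No condition on the central value appears, since $k_1=h$.
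\end{example}

\begin{example}
The same newforms of weight $6$ give parameters $[1]\oplus\pi[4]$ of genus $4$, with $c=3$. By Theorem~\ref{thm:siegel}, such an eigensystem comes from a Hodge class exactly when $L(\frac12,\pi)\ne0$. These are the first tropical cycles that we show to be Hodge but cannot show to be algebraic.
\end{example}

\end{document}
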